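\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\Core}{Core}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fix}{fix}
\newcommand{\EE}{\mathbb E}
\newcommand{\II}{\mathbb I}
\newcommand{\CC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\new}{\mathrm{new}}
\newcommand{\Edir}{E^{\mathrm{dir}}}
\newcommand{\hB}{{\widehat B}}
\newcommand{\cl}{\overline\Omega}

\begin{document}

\title[Tangles Account for All Outliers]
{On the Relativized Alon Conjecture: Tangles Account for All Outliers}
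\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the new eigenvalues of a random covering map of degree $n$ to a fixed
graph that lie away from the spectrum of the universal cover. We show that,
outside an event whose probability is any prescribed negative power of $n$, the
number and approximate position of these outliers are determined by a subgraph of
bounded size. This holds for every connected base graph, in the permutation,
involution, and full cycle models, and for every operator of finite range,
self-adjoint or not.

It follows that the algebraic power of these models is $+\infty$ over every regular
base graph, which is the strongest form of a conjecture of Friedman and Kohler.
We also determine the probability of an outlier asymptotically, and not only up to
a constant factor. For all but countably many thresholds it is
$c\,n^{-\tau}+O(n^{-\tau-1})$, where $\tau$ is the least order of a subgraph that
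creates such an outlier and $c$ is the sum of $1/\#\Aut(\psi)$ over the finitely
many such subgraphs, $\psi$, of order $\tau$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the rare event that a random covering map $G\to B$, of large
degree $n$, has a new eigenvalue far from the spectrum of the universal cover of
$B$. When $B$ is $d$-regular, Friedman and Kohler \cite{FK5} proved that a new
adjacency eigenvalue of absolute value above $2(d-1)^{1/2}+\epsilon$ appears with
probability $O(1/n)$. More precisely, for small $\epsilon$ they placed this
probability between constant multiples of $n^{-\tau_2}$ and $n^{-\tau_1}$, where
$$
\tau_1=\min(\tau_{\rm tang},\tau_{\rm alg}),\qquad
\tau_2=\min(\tau_{\rm tang},\tau_{\rm alg}+1).
$$
The {\em tangle power}, $\tau_{\rm tang}$, accounts for outliers forced by small
dense subgraphs, called {\em tangles}; the {\em algebraic power}, $\tau_{\rm alg}$,
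accounts for all others. They conjectured that $\tau_{\rm alg}=+\infty$ in each of
their {\em basic models}, and proved this when $B$ is Ramanujan \cite{FK6}.

We prove this conjecture as a consequence of a theorem that needs no regularity and
applies to any operator of finite range. Roughly, our first main theorem says that
for each $r$, with probability $1-O(n^{-r})$, the outliers of $G$ match, one for
one, the outliers of an infinite graph obtained by attaching trees to a bounded
subgraph of $G$. Our second main theorem computes the probability of seeing at least
$m$ outliers in a given region, including the leading constant.

Let us compare this with what is known. Bordenave \cite{Bor} bounded the new
Hashimoto spectral radius over arbitrary base graphs, and Bordenave and Collins
\cite{BC} showed that self-adjoint polynomials in random permutations have no
outliers with probability tending to one. Chen, Garza-Vargas, Tropp, and van Handel
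\cite{CGTV} found, up to constant factors, the tail of the second eigenvalue when $B$
is a bouquet of whole-loops; the exponent is a step function of the threshold.

The closest work is that of Parraud \cite{Par}, on the permutation model. He extends
this ``staircase,'' again up to constant factors, to polynomials with non-negative
coefficients, and so to adjacency matrices over general base graphs. In particular,
the order of magnitude $n^{-\tau_{\rm tang}}$ in the permutation model follows from
his work. For a general self-adjoint polynomial he confines the spectrum, with
probability $1-O(n^{-r})$, to a neighbourhood of the spectra of certain infinite
graphs together with the old eigenvalue, and he leaves open whether the old
eigenvalue can be discarded when one restricts to new functions. We go beyond these
results in four ways.
\begin{enumerate}
\item We attribute the outliers to the tangles actually present in $G$, to every
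polynomial order. This is what $\tau_{\rm alg}=+\infty$ requires.
\item We obtain asymptotic formulas with explicit leading constants.
\item We allow arbitrary matrix coefficients, spectral gaps, and multiplicities, and
we show that the old eigenvalues can always be discarded.
\item We treat all the basic models, including those with involutions and full cycles.
\end{enumerate}
Regarding~(1), Addario-Berry and Griffiths \cite{AG} showed that large new eigenvalues
are explained by small subgraphs up to a large constant factor, and asked about
eigenvalues that are only slightly large. Also, Huang and Xu \cite{HX} recently proved
a local law, with arbitrary polynomial failure probability, for adjacency matrices of
lifts of a simple graph of minimum degree three or more, conditioned to be tree-like
up to a logarithmic radius.

The proof has two steps. We first show that covers with an outlier and with
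{\em no} small subgraph having more edges than vertices are extremely rare
(Lemma~\ref{le_main}). Here we use the polynomial method of \cite{CGTV}, the removal
of tangles by inclusion-exclusion from \cite{Fr08,FK5}, and the centred matrices of
\cite{Bor}. The role of walks that traverse each edge twice is familiar from
\cite{Pud}, and our way of cutting such walks extends \cite[Lemma~2.4]{Fr03}; see
\cite{BC2,CGTV} for related estimates. In the second step we destroy the tangles of a
general cover by boundedly many switchings and compare resolvents; switchings and
resolvents are also combined, for a different purpose, in \cite{BHY,HX}. This step
loses a power of $n$ in probability, which the first step lets us afford.

Section~\ref{se_defs} fixes the terminology, and Section~\ref{se_results} states our
results and the few that we quote. Sections~\ref{se_small}--\ref{se_main_lemma} carry
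out the first step, and Section~\ref{se_switch} the second.
Section~\ref{se_rest} deduces the remaining theorems. Section~\ref{se_example} gives
an example and describes the thresholds that our formulas do not cover.

\section{Review of the Main Definitions}\label{se_defs}

\subsection{Graphs, Cores, and Relative Trees}

We follow the conventions of \cite{FK5}. A graph $G$ has vertices $V_G$, directed
edges $\Edir_G$, and an involution $\iota$ reversing directed edges, whose orbits form
the edge set $E_G$. A {\em half-loop} is a directed edge fixed by $\iota$; it adds
one to the degree of its vertex. Other self-loops are {\em whole-loops}. The
{\em order} of a finite graph is $\ord(G)=\#E_G-\#V_G$. A graph is {\em pruned} if
all degrees are at least two. We write $A_G$ and $H_G$ for the adjacency and Hashimoto
(non-backtracking) operators, and, for finite $G$, $\mu_1(G)$ for the Perron-Frobenius
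eigenvalue of $H_G$.

Throughout, $B$ is a fixed finite connected graph with at least one edge. A
{\em $B$-graph} is a graph with a morphism to $B$. It is {\em \'etale} (respectively,
a {\em cover}) if the directed edges leaving each vertex map injectively
(respectively, bijectively) to those leaving its image. Isomorphisms and automorphisms
are always those of $B$-graphs. For a finite \'etale $B$-graph $\psi$, the
{\em relative tree} $\Tree(\psi)$ is the cover of $B$ obtained by attaching trees to
the vertices of $\psi$. When $\psi$ is one vertex with no edges, this is the universal
cover, $\hB$.

\begin{definition}
A {\em core} is a finite $B$-graph, possibly empty, each of whose components is
pruned and of positive order. An {\em $L$-core} is a nonempty connected core with at
most $L$ edges. We write $\Core_L(G)$ for the union of the $L$-cores in $G$, and say
that $G$ is {\em $L$-free} if there are none.
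\end{definition}

\subsection{The Basic Models}

A cover $G$ on $V_B\times[n]$ is given by permutations $\sigma(e)$ of $[n]$, for
$e\in\Edir_B$, with $\sigma(\iota e)=\sigma(e)^{-1}$. In the {\em basic models} of
\cite{FK5} these are independent for distinct edges. If $e$ is a half-loop, then
$\sigma(e)$ is a uniform involution with no fixed point ($n$ even) or one fixed point
($n$ odd); when $B$ has half-loops, $n$ is restricted to one parity. In the
{\em uniform models} every other $\sigma(e)$ is a uniform permutation. A
{\em cyclic model} is a uniform model conditioned on $\sigma(e)$ being an $n$-cycle
for each whole-loop $e$; this event has probability at least $n^{-\#E_B}$.

Each such $G$ is a subgraph of the $B$-graph $K_n$ on $V_B\times[n]$ that has a directed
edge $(e,i,j)$ from $({\rm tail}(e),i)$ to $({\rm head}(e),j)$ for all $e,i,j$, with
$\iota(e,i,j)=(\iota e,j,i)$. Call a finite $B$-graph {\em feasible} if
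\begin{enumerate}
\item it is \'etale;
\item over each half-loop of $B$ it has no half-loop ($n$ even) or at most one
($n$ odd); and
\item in a cyclic model, none of its cycles lies over a single whole-loop of $B$.
\end{enumerate}
These are the graphs that {\em occur} in the model, in the language of \cite{FK5}.
Let $S\subset K_n$ have $a_e$ edges over each $e\in E_B$, with $n>2\#E_S+1$. A direct
count shows that $\Prob[S\subset G]=0$ unless $S$ is feasible, in which case
\begin{equation}\label{eq_prob}
\Prob[S\subset G]=\prod_{e\in E_B}p_e(a_e),\qquad
p_e(a)=\prod_{i=0}^{a-1}\frac1{n-\alpha_e-\beta_e i}.
\end{equation}
Here $(\alpha_e,\beta_e)$ is $(0,1)$ for a permutation, $(1,1)$ for an $n$-cycle,
and $(1,2)$ or $(0,2)$ for an involution with $n$ even or odd, respectively.

\subsection{Local Operators}

Let $\Pi$ be the set of non-backtracking walks in $B$, including those of length
zero. It is a groupoid under concatenation followed by cancellation. We write $|w|$
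for the length of $w$. If $x$ is a vertex of a cover lying over the first vertex of
$w$, then $xw$ denotes the last vertex of the lift of $w$ from $x$.

A {\em local operator} is a finitely supported function $X$ from $\Pi$ to the complex
$D\times D$ matrices. It has {\em range} $R\ge1$ if $X(w)=0$ for $|w|>R$. On any
cover $G$, finite or not, it acts on $\ell^2(V_G;\CC^D)$ by
$$
(X_Gf)(x)=\sum_w X(w)f(xw),\qquad\mbox{so that}\quad \|X_G\|\le\sum_w\|X(w)\|.
$$
Sums, products, and adjoints of local operators are local. The adjacency operator is
local. So is $H_G\oplus0$, with $D=\#\Edir_B$, if we store the value of a function on
a directed edge at its tail. Over a bouquet of whole-loops, local operators are the
polynomials in the permutations and their inverses with matrix coefficients.

If $G$ has finite degree, then $X_G$ preserves the {\em old} functions, which are
constant on fibres, and acts on them as $X_B$. It also preserves the {\em new}
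functions, which sum to zero on each fibre; let $X_G^\new$ be this restriction and
$\rho^\new(X_G)$ its spectral radius. For closed $w\in\Pi$, let $\fix(w)$ be the number
of $x\in V_G$ with $xw=x$. Then
\begin{equation}\label{eq_trace}
\Trace(X_G^\new)=\sum_{w\ {\rm closed}}\Trace\bigl(X(w)\bigr)\,\bigl(\fix(w)-1\bigr).
\end{equation}

\subsection{Windows}

Let $\cU$ be the unbounded component of $\CC\setminus\Spec(X_\hB)$. For self-adjoint
$X$ this is the entire complement, spectral gaps included. A {\em window} is a bounded
open set $\Omega\subset\CC$ with $\cl\subset\cU$. We write $m_G(\Omega)$ for the
number of eigenvalues of $X_G^\new$ in $\Omega$, and $m_\psi(\Omega)$ for that of
$X_{\Tree(\psi)}$, both with algebraic multiplicity; similarly for $\cl$. We will see
in Subsection~\ref{su_switch} that the spectrum of $X_{\Tree(\psi)}$ in $\cU$ consists
of isolated eigenvalues of finite multiplicity. For empty $\psi$ we have $m_\psi=0$.

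\section{Main Results}\label{se_results}

In this section $G$ is a random cover of degree $n$ in any basic model over $B$.
Implied constants never depend on $n$.

\subsection{The First Main Theorem}

\begin{theorem}\label{th_first}
Let $X$ be a local operator, $\Omega$ a window, and $r\ge0$, $L_0\ge1$ integers. There
is an $L$ such that, with probability $1-O(n^{-r-1})$, $G$ contains a core
$\psi\supset\Core_{L_0}(G)$, of order at most $r$ and with at most $L$ edges, for which
\begin{equation}\label{eq_match}
m_\psi(\Omega)\le m_G(\Omega)\le m_G(\cl)\le m_\psi(\cl).
\end{equation}
\end{theorem}

There are only countably many cores. Hence all four numbers in \eqref{eq_match} are
equal as soon as $\partial\Omega$ avoids a countable set that depends only on $X$.

\subsection{The Second Main Theorem}

Fix $X$, $\Omega$, and an integer $m\ge1$. Let $\tau$ be the least order of a feasible
core with $m_\psi(\Omega)\ge m$, and let $\cM$ be the set of isomorphism classes of
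such cores of order $\tau$. Define $\bar\tau$ in the same way using $\cl$. A least
order over the empty set is $+\infty$, so $1\le\bar\tau\le\tau\le+\infty$.

\begin{theorem}\label{th_second}
Let $P_n=\Prob[m_G(\Omega)\ge m]$.
\begin{enumerate}
\item We have $P_n=O(n^{-j})$ for each integer $j\le\bar\tau$. If $\tau$ is finite,
then $P_n\ge c\,n^{-\tau}$ for some $c>0$ and all large $n$.
\item If $\bar\tau=\tau<\infty$, then $\cM$ is finite.
\item If $\tau$ is finite, and no feasible core of order at most $\tau$ has
$m_\psi(\Omega)<m\le m_\psi(\cl)$, then
$$
P_n=n^{-\tau}\sum_{\psi\in\cM}\frac1{\#\Aut(\psi)}+O(n^{-\tau-1}).
$$
\end{enumerate}
\end{theorem}

For self-adjoint operators the upper bound depends only polynomially on the distance
to the relevant spectra. The next theorem also settles the question from \cite{Par}
mentioned in the introduction.

\begin{theorem}\label{th_quant}
Let $X$ be self-adjoint and $r\ge1$. Let $\Sigma_r$ be the closure of the union of
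$\Spec(X_\hB)$ and the sets $\Spec(X_{\Tree(\psi)})$ over feasible cores of order less
than $r$. There are $C,K$ such that for all $n$ and $0<\epsilon\le1$,
$$
\Prob\bigl[\Spec(X_G^\new)\not\subset\Sigma_r+(-\epsilon,\epsilon)\bigr]
\le C\epsilon^{-K}n^{-r}.
$$
\end{theorem}

\subsection{Adjacency and Hashimoto Eigenvalues}

Set
$$
\rho_A=\|A_\hB\|,\quad s_A(\psi)=\|A_{\Tree(\psi)}\|,\qquad
\rho_H=\mu_1^{1/2}(B),\quad s_H(\psi)=\mu_1(\psi).
$$
For $X\in\{A,H\}$ and $\lambda\ge\rho_X$, let $\tau_X(\lambda)$ be the least order of
a feasible core with $s_X(\psi)>\lambda$.

\begin{theorem}\label{th_AH}
Let $X\in\{A,H\}$ and $\lambda>\rho_X$, and suppose that $\tau=\tau_X(\lambda)$ is
finite. If no feasible core of order less than $\tau$ has $s_X(\psi)=\lambda$, then
$\Prob[\rho^\new(X_G)>\lambda]=\Theta(n^{-\tau})$. If none of order $\tau$ does
either, then
\begin{equation}\label{eq_exact}
\Prob[\rho^\new(X_G)>\lambda]=n^{-\tau}\sum_\psi\frac1{\#\Aut(\psi)}+O(n^{-\tau-1}),
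\end{equation}
summed over the finitely many isomorphism classes of feasible cores of order $\tau$
with $s_X(\psi)>\lambda$.
\end{theorem}

\subsection{The Conjecture of Friedman and Kohler}

Let $B$ be $d$-regular with $d\ge3$, and write $\lambda(\nu)=\nu+(d-1)/\nu$. We recall
some definitions from \cite{FK5}. The {\em tangle power}, $\tau_{\rm tang}$, is the
least order of a connected feasible graph with $\mu_1>(d-1)^{1/2}$. A graph is in
${\rm TangleFree}(\ge\nu,<r)$ if it has no connected subgraph of order less than $r$
with $\mu_1\ge\nu$. For $(d-1)^{1/2}<\nu<d-1$, consider
\begin{equation}\label{eq_alg}
\EE\Bigl[\II_{{\rm TangleFree}(\ge\nu,<r)}(G)\;
\#\bigl\{t\in\Spec(A_G^\new):|t|>\lambda(\nu)+\epsilon\bigr\}\Bigr],
\end{equation}
counting with multiplicity. Then $\tau_{\rm alg}(\nu,r)$ is the integer $j$ such that
\eqref{eq_alg} is $\Theta(n^{-j})$ for all small $\epsilon>0$, or $+\infty$ if it
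decays faster than any power. The {\em algebraic power}, $\tau_{\rm alg}$, is the
supremum of these numbers.

\begin{theorem}\label{th_conj}
In every basic model over a connected $d$-regular graph, $d\ge3$, we have
$\tau_{\rm alg}(\nu,r)\ge r$ for all $\nu$ and $r$, and hence
$\tau_{\rm alg}=+\infty$. Moreover $\tau_{\rm tang}$ is finite, and for all
sufficiently small $\epsilon>0$,
$$
\Prob\bigl[\rho^\new(A_G)>2(d-1)^{1/2}+\epsilon\bigr]=\Theta(n^{-\tau_{\rm tang}}).
$$
\end{theorem}

This proves all three parts of \cite[Conjecture~3.11]{FK5}. For all but countably many
of these $\epsilon$, \eqref{eq_exact} gives the leading constant.

\subsection{Results Needed from Elsewhere}\label{su_quoted}

We quote four standard facts.
\begin{enumerate}
\item[(F1)] (Markov's inequality.) A polynomial $P$ of degree at most $q$ satisfies
$\max_I|P'|\le(2q^2/a)\max_I|P|$ on $I=[0,a]$.
\item[(F2)] (See \cite[Section~4]{CGTV}.) If $\cD$ is a compactly supported
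distribution on the real line with $\limsup_p|\cD(t^p)|^{1/p}\le\rho$, then $\cD$ is
supported in $[-\rho,\rho]$.
\item[(F3)] (Weinstein-Aronszajn; \cite[Section~IV.6]{Kato}.) Let $T$ be a bounded
operator and $\Delta$ an operator of finite rank. Suppose that
$\det(I-(z-T)^{-1}\Delta)$ does not vanish identically on a connected open subset of
the resolvent set of $T$. Then its zeros there are the points of $\Spec(T+\Delta)$ in
that subset, and each is an eigenvalue whose algebraic multiplicity is the order of
the zero.
\item[(F4)] (Ihara's formula; \cite[Theorem~4.1]{FK5} allows half-loops.) For a finite
graph $\psi$ with diagonal degree matrix $D_\psi$, a number $\mu\ne\pm1$ is an
eigenvalue of $H_\psi$ iff $\mu^2I-\mu A_\psi+D_\psi-I$ is singular.
\end{enumerate}

\section{Small Subgraphs of Random Covers}\label{se_small}

\begin{lemma}\label{le_order}
Let $S,\psi$ be finite subgraphs of a $B$-graph, with $\psi$ a core not contained in
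$S$. Then $\ord(S\cup\psi)>\ord(S)$. Consequently a finite union of cores is a core,
and a union of $L$-cores that has order at most $r$ has at most $rL$ edges.
\end{lemma}
\begin{proof}
Adding components one at a time, we may assume that $\psi$ is connected. The claim is
clear if $\psi$ is disjoint from $S$. Otherwise let $V',E'$ be the vertices and edges
of $\psi$ not in $S$. Each edge of $\psi$ meeting $V'$ lies in $E'$, and by connectivity
some edge of $E'$ has an endpoint outside $V'$. Hence
$2\#V'\le\sum_{v\in V'}\deg_\psi(v)\le2\#E'-1$, so $\#E'>\#V'$. For the last claims,
add the cores one at a time, skipping those that contribute nothing.
\end{proof}

\begin{lemma}\label{le_small}
Fix a basic model and integers $L\ge1$, $r\ge0$.
\begin{enumerate}
\item The expected number of subgraphs of $G$ isomorphic to a fixed $B$-graph $S$ is
$(1+O(1/n))\,n^{-\ord(S)}/\#\Aut(S)$ if $S$ is feasible, and is zero for large $n$
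otherwise.
\item $\Prob[\ord(\Core_L(G))>r]=O(n^{-r-1})$.
\item With probability $1-O(n^{-r})$, $G$ has at most $n^{1/2}$ cycles of length at
most $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(1) follows from \eqref{eq_prob}. On the event in~(2), Lemma~\ref{le_order} gives
a union of at most $r+1$ $L$-cores that has order at least $r+1$; now apply~(1).
For~(3), a union of cycles is pruned and so has non-negative order. By~(1), every
moment of the number of short cycles is therefore bounded, and we use the moment of
order $2r$.
\end{proof}

\begin{lemma}\label{le_weight}
For all $L,r\ge1$ there is an integer $M$ and a random variable
\begin{equation}\label{eq_W}
W=\sum_S a(S)\,\II[S\subset G]\qquad\mbox{with}\qquad
\EE\bigl|W-\II[G\mbox{ is $L$-free}]\bigr|=O(n^{-r-1}).
\end{equation}
Here $S$ ranges over the cores in $K_n$ with at most $M$ edges, and $a(S)$ depends
only on the isomorphism class of $S$.
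\end{lemma}
\begin{proof}
Let $N$ be the number of $L$-cores in $G$, let $J=2^{rL}$, and set
$W=\sum_{j=0}^J(-1)^j\binom Nj$. This has the required form with $M=JL$, and it differs
from $\II[N=0]$ by at most $\binom N{J+1}$. A core is determined by its edge set, so a
union of $J+1$ distinct $L$-cores has more than $rL$ edges, and hence order more than
$r$. Lemma~\ref{le_small}(1) now gives $\EE\binom N{J+1}=O(n^{-r-1})$.
\end{proof}

\section{Asymptotic Expansions}\label{se_expansions}

This section is the polynomial method of \cite{CGTV}, with a weight inserted. Fix a
basic model and $r\ge1$. Let $W$ be either as in Lemma~\ref{le_weight} or the constant
$1$ (with $M=0$). In both cases $\EE|W|=O(1)$.

\begin{lemma}\label{le_poly}
For each closed $w\in\Pi$ and all large $n$, $\EE[W(\fix(w)-1)]$ is a rational function
of $n$, with an expansion $\sum_{k\ge-1}c_k(w)n^{-k}$. Moreover, with $\kappa=4(r+1)$,
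there is a $C$ for which the following holds. Let $q\ge1$, and suppose that
$$
\Phi=\sum_{w\ {\rm closed},\ |w|\le q}\phi(w)\bigl(\fix(w)-1\bigr)
$$
satisfies $|\Phi|\le n$ on every cover of every degree $n$. Then the numbers
$c_k(\Phi)=\sum_w\phi(w)c_k(w)$ satisfy $|c_k(\Phi)|\le Cq^\kappa$ for $k<r$, and for
all degrees $n$ of the model,
$$
\Bigl|\EE[W\Phi]-\sum_{k=-1}^{r-1}c_k(\Phi)n^{-k}\Bigr|\le Cq^\kappa n^{-r}.
$$
\end{lemma}
\begin{proof}
Put $s=q+M$ and $t=1/n$, with $n>2s+1$. Expand $W\fix(w)$ over pairs consisting of an
$S$ from \eqref{eq_W} and a closed lift of $w$ to $K_n$, and group these pairs up to
relabelling within fibres. Let $Z$ be the union of $S$ and the lift, with $a_e$ edges
over $e$ and $b_v$ vertices over $v$. Then $\#E_Z\le s$, and $\ord(Z)\ge-1$ by
Lemma~\ref{le_order}. By \eqref{eq_prob}, each group contributes to
$t\,\EE[W\fix(w)]$ a constant multiple of
$$
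t^{1+\ord(Z)}\prod_{v\in V_B}\prod_{i<b_v}(1-it)\Big/
\prod_{e\in E_B}\prod_{i<a_e}\bigl(1-(\alpha_e+\beta_ei)t\bigr).
$$
The same holds for $t\,\EE[W]$. This proves the first claim, and shows that
$$
t\,\EE[W\Phi]=\frac{P(t)}{g(t)},\qquad
g(t)=\prod_{e\in E_B}\prod_{i<s}\bigl(1-(\alpha_e+\beta_ei)t\bigr),
$$
where $P$ has degree at most $q_1=1+(1+\#E_B)s=O(q)$.

Let $n_0=8q_1^2$ and $I=[0,1/n_0]$. We have $|P(1/n)|\le\EE|W|=O(1)$ for each degree
$n\ge n_0$ of the model, and every point of $I$ is within $2/n_0^2$ of such a $1/n$.
By (F1), $\max_I|P|\le O(1)+\frac12\max_I|P|$. So $P=O(1)$ on $I$, and repeated use of
(F1) gives $P^{(j)}=O(q^{4j})$ there, for each fixed $j$. The sum of the numbers
$\alpha_e+\beta_ei$ appearing in $g$ is at most $q_1^2$, so $|g|\ge3/4$ on the complex
disc $|t|\le2/n_0$. Cauchy's estimate gives $(1/g)^{(j)}=O(q^{2j})$ on $I$. Hence
$(P/g)^{(j)}=O(q^{4j})$ on $I$.

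It follows that $c_k(\Phi)=O(q^{4(k+1)})$, and Taylor's theorem gives the last claim
for $n\ge n_0$. For $n<n_0=O(q^2)$, the term $\EE[W\Phi]=O(n)$ and each
$c_k(\Phi)n^{-k}$ are separately $O(q^\kappa n^{-r})$.
\end{proof}

Taking $\Phi=\fix(w)-1$ gives
\begin{equation}\label{eq_ck}
|c_k(w)|\le C(1+|w|)^\kappa\qquad(k<r).
\end{equation}

\begin{lemma}\label{le_smooth}
Let $X$ be a self-adjoint local operator and $\Lambda>\sum_w\|X(w)\|$. There are
distributions $\cD_{-1},\ldots,\cD_{r-1}$ supported in $[-\Lambda,\Lambda]$, and a
constant $C$, such that for all smooth $h$ and all $n$,
\begin{equation}\label{eq_smooth}
\Bigl|\EE\bigl[W\Trace h(X_G^\new)\bigr]-\sum_{k=-1}^{r-1}\cD_k(h)n^{-k}\Bigr|
\le C\|h\|_{C^{\kappa+2}[-\Lambda,\Lambda]}\,n^{-r}.
\end{equation}
Their moments are $\cD_k(t^p)=\sum_{w\ {\rm closed}}\Trace(X^p(w))\,c_k(w)$.
\end{lemma}
\begin{proof}
Let $T_q$ be the Chebyshev polynomial of degree $q$ and
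$\Phi_q=\Trace T_q(X_G^\new/\Lambda)$. By \eqref{eq_trace}, Lemma~\ref{le_poly} applies
to $\Phi_q/(D\,\#V_B)$, with walks of length at most $qR$. Write
$h(t)=\sum_qh_qT_q(t/\Lambda)$ on $[-\Lambda,\Lambda]$. The $h_q$ are the Fourier
cosine coefficients of $h(\Lambda\cos\theta)$, so
$|h_q|=O(\|h\|_{C^{\kappa+2}}(1+q)^{-\kappa-2})$. Define
$\cD_k(h)=\sum_qh_qc_k(\Phi_q)$ and sum the estimates of Lemma~\ref{le_poly}. The
moment formula holds by linearity.
\end{proof}

\section{Only Exceptional Walks Contribute}\label{se_exceptional}

In this section the model is uniform, $r\ge2$ and $L$ are fixed, and $W,M$ are those
of Lemma~\ref{le_weight}.

\subsection{Exceptional Walks and Their Arcs}

\begin{definition}\label{de_exc}
A closed $w\in\Pi$ is {\em $(r,L,s)$-exceptional} if it has length zero, or if it has
a closed lift $\gamma$ to some $K_n$, with visited subgraph $Y$, such that
\begin{enumerate}
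\item[(a)] $\ord(Y)<r$;
\item[(b)] the edges that $\gamma$ traverses at least $r$ times contain no $L$-core; and
\item[(c)] at most $s$ edges are traversed exactly once.
\end{enumerate}
Traversals in both directions are counted, and $Y$ need not be \'etale.
\end{definition}

Let $\gamma$ be a closed lift of a $w\in\Pi$ of positive length, satisfying~(a). The
{\em nodes} of $Y$ are the first vertex of $\gamma$, the vertices of degree at least
three, and the vertices with a half-loop. Since $w$ is non-backtracking, every vertex
other than the first has two outgoing directed edges with distinct images in $B$. In
particular, each vertex that is not a node has degree two, and $Y$ is \'etale there.
The nodes cut $Y$ into paths that we call {\em arcs}; a half-loop is an arc by itself.
The walk $\gamma$ is a concatenation of complete traversals of arcs. If $Y$ has $o$
half-loops, then
\begin{equation}\label{eq_degrees}
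o+\sum_{v\in V_Y}(\deg(v)-2)=2\ord(Y).
\end{equation}
Only the first vertex can contribute a negative term, namely $-1$. Hence there are at
most $2r$ nodes. The number of arcs is the number of nodes plus $\ord(Y)$, so it is at
most $3r$.

\subsection{The Vanishing Lemma}

\begin{lemma}\label{le_vanish}
There is an $s=s(B,r,L)$ such that $c_k(w)=0$ for all $k<r$ whenever the closed walk
$w$ is not $(r,L,s)$-exceptional.
\end{lemma}
\begin{proof}
Set $u=2(M+r+1)$ and $s=6r+2M+u\,\#E_B$. Fix a $w$ that is not exceptional. We must
show that $\EE[W(\fix(w)-1)]=O(n^{-r})$, and the constants may now depend on $w$.

For an edge $f$ of $K_n$ let $\II_f=\II[f\in E_G]$. Subtracting $1/n$ from all entries
of a permutation matrix projects away the constant vector. Doing this for each letter
of $w$ and taking the trace of the product gives
$$
\fix(w)-1=\sum_\gamma\xi_\gamma,\qquad
\xi_\gamma=\prod_{f\in E_Y}(\II_f-1/n)^{k_f},
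$$
where $\gamma$ runs over the closed lifts of $w$ to $K_n$ and $k_f$ counts the
traversals of $f$. Each centred matrix has absolute row sums at most $2$, so
$\sum_\gamma|\xi_\gamma|\le2^{|w|}n$. By \eqref{eq_W}, in any part of this sum we may
replace the weight $W$ by $\II[G\mbox{ is $L$-free}]$ at a cost of $O(n^{-r})$. Up to
relabelling within fibres the lifts fall into a bounded number of classes, each of size
$O(n^{\#V_Y})$. Each class violates (a), (b), or~(c).

Suppose that (a) fails. We have $|\xi_\gamma|\le\prod_f(\II_f+1/n)$, whose expectation
is $O(n^{-\#E_Y})$ by \eqref{eq_prob}. With the indicator as weight, the class
contributes $O(n^{-\ord(Y)})=O(n^{-r})$.

Suppose that (b) fails. Then $\ord(Y)\ge1$, as $Y$ is connected and contains an
$L$-core. If $G$ is $L$-free, then some edge $f_0$ with $k_{f_0}\ge r$ is missing from
$G$, and so $|\xi_\gamma|\le n^{-r}\prod_{f\ne f_0}(\II_f+1/n)$. Summing over $f_0$,
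with the indicator as weight, the class contributes $O(n^{-r+1-\ord(Y)})=O(n^{-r})$.

Finally, suppose that (a) holds and (c) fails; here we keep the weight $W$. Fix
$\gamma$ and an $S$ from \eqref{eq_W}, which has at most $M$ vertices. At most $6r+2M$
edges of $Y$ meet a node or a vertex of $S$. So there is a set $U$ of $u$ edges, all
traversed once and all over the same $e\in E_B$, that meet neither. No edge of $U$ is
a half-loop, and $Y\cup S$ is \'etale at their endpoints. Therefore, in a uniform
model, adding edges of $U$ to a subgraph of $Y\cup S$ does not affect its feasibility.

Since $\II_f^2=\II_f$, we can expand
$$
\prod_{f\in E_Y\setminus U}(\II_f-1/n)^{k_f}
=\sum_{E\subset E_Y\setminus U}\eta_E\prod_{f\in E}\II_f,\qquad
\eta_E=O\bigl(n^{-(\#E_Y-u-\#E)}\bigr).
$$
Fix $E$, and let $E\cup E_S$ have $a_{e'}$ edges over each $e'\in E_B$. The
expectation of $\prod_{f\in E\cup E_S}\II_f\prod_{f\in U}(\II_f-1/n)$ is either zero or
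$\prod_{e'\ne e}p_{e'}(a_{e'})$ times
\begin{equation}\label{eq_difference}
\sum_{j=0}^u\binom uj\Bigl(\frac{-1}n\Bigr)^{u-j}p_e(a_e+j)
=n^{-a_e-u}\sum_{j=0}^u\binom uj(-1)^{u-j}\varphi_j(1/n),
\end{equation}
where
$$
\varphi_j(t)=\exp\Bigl(\sum_{l\ge1}\frac{t^l}l\sum_{i<a_e+j}(\alpha_e+\beta_ei)^l\Bigr).
$$
The inner sum is a polynomial in $j$ of degree $l+1\le2l$. So the coefficient of $t^l$
in $\varphi_j$ is a polynomial in $j$ of degree at most $2l$, and its $u$-th finite
difference vanishes for $l<u/2$. Thus \eqref{eq_difference} is $O(n^{-a_e-u-u/2})$, and
$$
\EE\bigl[\II[S\subset G]\,\xi_\gamma\bigr]=O(n^{-\#E_Y-u/2}),
$$
uniformly in $S$. There are $O(n^M)$ choices of $S$, and $\ord(Y)\ge-1$. So the class
contributes $O(n^{M+1-u/2})=O(n^{-r})$.
\end{proof}

\section{Covers Without Small Cores}\label{se_main_lemma}

In this section $X$ is a local operator of range $R$, $\rho=\|X_\hB\|$, and $b$ is the
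largest number of vertices in a ball of radius $R$ in $\hB$.

\subsection{A First Passage Estimate}

A {\em scheme} with $N$ pieces and $k$ variables is a formal product $v_1\cdots v_N$ in
which each $v_j$ is either a fixed element of $\Pi$ or one of
$y_1^{\pm1},\ldots,y_k^{\pm1}$. Each variable $y_i$ has prescribed endpoints in $B$,
and must appear at least twice. We say that $w\in\Pi$ {\em fits} the scheme if some
substitution of walks for the variables yields $w$ with no cancellation.

\begin{lemma}\label{le_passage}
For any such scheme and any $p\ge1$,
$$
\sum_{w\ {\rm fits}}\|X^p(w)\|\le D^k\,b^N\binom{p+N}N\rho^p.
$$
\end{lemma}
\begin{proof}
Given a vertex of $B$, we realize $\hB$ as the set of walks in $\Pi$ from that vertex.
Then the $(g,g')$ block of $X_\hB$ is $X(g^{-1}g')$. Let $Q$ be the projection onto the
functions vanishing on the ball $\{|g|\le R\}$, and let $J_t(g,h)$ be the $(g,h)$ block
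of $(QX_\hB)^t$. This operator has norm at most $\rho^t$, so
\begin{equation}\label{eq_J}
\|J_t(g,h)\|\le\rho^t,\qquad\sum_g\|J_t(g,h)\|^2\le D\rho^{2t}.
\end{equation}

Let $w=v_1\cdots v_N$ with no cancellation, and put $w_j=v_1\cdots v_j$. The matrix
$X^p(w)$ is the sum of the ordered products $\prod_iX(g_{i-1}^{-1}g_i)$ over sequences
$g_0,\ldots,g_p$ that go from the trivial walk $w_0$ to $w$ in steps of length at most
$R$. Let $T_0=0$, and let $T_j$ be the first time, not before $T_{j-1}$, at which the
sequence is within distance $R$ of $w_j$.

These times exist. Indeed, at time $T_{j-1}$ the sequence is within $R$ of $w_{j-1}$.
If it is not within $R$ of $w_j$, then it is in the component of $\hB\setminus\{w_j\}$
containing $w_{j-1}$. That component does not contain $w$, and the sequence cannot
leave it without coming within $R$ of $w_j$.

Write $g_{T_j}=w_jh_j$, so that $|h_j|\le R$ and $h_0$ is trivial. Translating the
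$j$-th stretch of the sequence by $w_j^{-1}$ gives the identity
$$
X^p(w)=\sum_{t_1+\cdots+t_{N+1}=p}\ \sum_{h_1,\ldots,h_N}
\Bigl(\prod_{j=1}^NJ_{t_j}(v_j^{-1}h_{j-1},h_j)\Bigr)X^{t_{N+1}}(h_N^{-1}).
$$
There are at most $b^N\binom{p+N}N$ choices of the $t_j$ and $h_j$, and the set of
choices depends only on the scheme. Fix one, take norms, and sum over all values of the
variables. The maps $y\mapsto y^{\pm1}h$ are injective. So for each variable we may
apply the Cauchy-Schwarz inequality and the second bound in \eqref{eq_J} to two of its
appearances. We bound the other factors $J_{t_j}$ by $\rho^{t_j}$, and the final factor
by $\rho^{t_{N+1}}$. The result is at most $D^k\rho^p$.
\end{proof}

\subsection{Counting Schemes}

\begin{lemma}\label{le_count}
For all $r\ge2$ and $\epsilon>0$ there is an $L$ such that, for every $s$,
$$
\limsup_{p\to\infty}\Bigl(\sum_{w\ (r,L,s)\mbox{\scriptsize-exceptional}}
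\|X^p(w)\|\Bigr)^{1/p}\le\rho+\epsilon.
$$
\end{lemma}
\begin{proof}
Let $\ell$ be a large integer and $L=3r\ell$. Walks of length zero contribute at most
$(\#V_B)\rho^p$. Consider an exceptional $w$ with $1\le|w|\le pR$, and a lift $\gamma$
as in Definition~\ref{de_exc}. Call an arc {\em short} if it has length less than
$\ell$ and is traversed at least $r$ times; {\em single} if it is traversed once; and
{\em variable} otherwise.

The short arcs have at most $L$ edges in all. No component of their union has positive
order, since pruning its leaves would give an $L$-core, against~(b). So each component
is a tree, or a tree with one extra edge. Such a graph has at most two non-backtracking
walks with given endpoints and length. Indeed, if the extra edge is a half-loop then
the walk uses it once or not at all, and if it closes a cycle then the walk is
determined by its direction around that cycle.

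Cut $\gamma$ into pieces, each of which is either a maximal run of short arcs or one
traversal of another arc. Arcs of length at least $\ell$ are traversed at most
$pR/\ell$ times in all, and the other arcs that are not short at most $3r^2$ times in
all. So the number of pieces is at most
$$
N_p=2\lfloor pR/\ell\rfloor+6r^2+1.
$$
Assign a variable to each variable arc, and replace each other piece by its image in
$B$. We obtain a scheme, with at most $3r$ variables, that $w$ fits.

This scheme is determined by the following data. The first is the graph formed by the
nodes and arcs, the images of the nodes in $B$, the kind of each arc, and the images in
$B$ of the short and single arcs. Single arcs have length at most $s$, so the number of
possibilities does not depend on $p$. The second is, for each piece, either a directed
arc, or two nodes and one of two choices for a run; this allows at most
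$6r+8r^2\le14r^2$ possibilities per piece. The third is the list of lengths of the
runs, with at most $\binom{pR+N_p}{N_p}$ possibilities. By Lemma~\ref{le_passage}, the
exceptional walks of positive length contribute at most
$$
C\,N_p\,(14r^2b)^{N_p}\binom{pR+N_p}{N_p}^2\rho^p,
$$
with $C$ independent of $p$. Since $N_p/p\to2R/\ell$, the $p$-th root of this bound
tends to $\theta(\ell)\rho$, where $\theta(\ell)$ does not depend on $s$ and tends to
$1$ as $\ell\to\infty$.
\end{proof}

\subsection{Main Lemma}

\begin{lemma}\label{le_main}
In a uniform model, let $X$ be a self-adjoint local operator. For all $r\ge2$ and
$\epsilon>0$ there is an $L$ such that
$$
\Prob\bigl[G\mbox{ is $L$-free and }\|X_G^\new\|>\|X_\hB\|+\epsilon\bigr]=O(n^{-r}).
$$
\end{lemma}
\begin{proof}
Choose $L$ by Lemma~\ref{le_count} with $\epsilon/3$, then $W$ by
Lemma~\ref{le_weight}, and then $s$ by Lemma~\ref{le_vanish}. For $k<r$,
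Lemmas~\ref{le_smooth} and~\ref{le_vanish} and \eqref{eq_ck} give
$$
|\cD_k(t^p)|\le CD(1+pR)^\kappa\sum_{w\ {\rm exceptional}}\|X^p(w)\|.
$$
By Lemma~\ref{le_count} and (F2), $\cD_k$ is supported in $|t|\le\rho+\epsilon/3$.
Take a smooth $h$ with values in $[0,1]$ that is $0$ for $|t|\le\rho+2\epsilon/3$ and
$1$ for $|t|\ge\rho+\epsilon$. Then \eqref{eq_smooth} gives
$\EE[W\Trace h(X_G^\new)]=O(n^{-r})$. The trace is $O(n)$, so by \eqref{eq_W} the same
bound holds with $\II[G\mbox{ is $L$-free}]$ in place of $W$. This last expectation
bounds the probability in question.
\end{proof}

\section{Switchings and the Proof of the First Main Theorem}\label{se_switch}

Fix a local operator $X$ of range $R$, not necessarily self-adjoint, and a window
$\Omega$.

\subsection{Switching a Relative Tree}\label{su_switch}

In a cover, let $f$ (from $x$ to $y$) and $f^*$ (from $x^*$ to $y^*\ne x^*$) be
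vertex-disjoint directed edges over the same $e\in\Edir_B$. To {\em switch} them is to
replace them by edges over $e$ from $x$ to $y^*$ and from $x^*$ to $y$. If $f$ is a
half-loop, we replace them instead by an edge from $x$ to $y^*$ and a half-loop at
$x^*$. The result is a cover on the same vertices, with the same number of half-loops
over each half-loop of $B$.

Let $\psi$ be a finite \'etale $B$-graph, with its edges oriented in any way. Let $T$
be the disjoint union of $\Tree(\psi)$ and one copy of $\hB$ for each edge $f$ of
$\psi$. In that copy choose an edge $f^*$ with the same image in $B$ as $f$. Let $T'$
be the result of switching all pairs $f,f^*$. The {\em marked} vertices are those of
$\psi$ and the endpoints of the $f^*$.

Deleting all $f$ and $f^*$ from $T$ leaves a forest with one marked vertex in each
component, and each endpoint of an $f^*$ lies on exactly one new edge of $T'$. So every
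component of $T'$ is a tree or a tree with one half-loop. That is, it is $\hB$ or the
quotient of $\hB$ by an involution. Functions on such a quotient are the invariant
functions on $\hB$, and these form a reducing subspace for every local operator. Hence
\begin{equation}\label{eq_Tprime}
\|(z-X_{T'})^{-1}\|\le\|(z-X_\hB)^{-1}\|\qquad(z\in\cU).
\end{equation}

Let $F$ be the finite set of vertices within distance $R$ of a marked vertex; it is the
same in $T$ and $T'$. The matrix $\Delta=X_T-X_{T'}$ vanishes outside $F\times F$.
Using a subscript $F$ for the $F\times F$ block, set
$$
d_\psi(z)=\det\bigl(I-[(z-X_{T'})^{-1}]_F\,\Delta_F\bigr).
$$
This function is holomorphic on $\cU$ and tends to $1$ at infinity. The operator $X_T$
is the direct sum of $X_{\Tree(\psi)}$ and copies of $X_\hB$. So by (F3) the spectrum of
$X_{\Tree(\psi)}$ in $\cU$ consists of isolated eigenvalues, and $m_\psi$ counts the
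zeros of $d_\psi$. For empty $\psi$ we take $d_\psi=1$.

\subsection{Switching a Finite Cover}

Suppose that a finite cover $G$ contains $\psi$, and that an edge $f^*$ of $G$ has been
chosen for each edge $f$ of $\psi$; this defines marked vertices in $G$. The choice is
{\em $k$-faithful} if the subgraphs induced on the vertices within distance $k$ of the
marked vertices, in $G$ and in $T$, are isomorphic by a map that respects $\psi$ and
each $f^*$. We write $G'$ for the result of switching all pairs $f,f^*$ in $G$. The
same map then identifies the corresponding subgraphs of $G'$ and $T'$.

\begin{lemma}\label{le_geometry}
Fix an \'etale core $\psi$, $k\ge1$, and $L'\ge\#E_\psi+2k+2$. Let $G$ be a cover from
a basic model with $\Core_{L'}(G)=\psi$ and with at most $n^{1/2}$ cycles of length at
most $L'$. If $n$ is sufficiently large, then there is a $k$-faithful choice, and the
resulting $G'$ is $k$-free.
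\end{lemma}
\begin{proof}
Take a breadth-first forest, rooted at $V_\psi$, of the radius $k$ neighbourhood of
$\psi$. Suppose that this neighbourhood had an edge outside both $\psi$ and the forest.
That edge, the forest paths from its ends to $\psi$, and the components of $\psi$ that
they reach would form an $L'$-core not contained in $\psi$. This is impossible, so the
neighbourhood is the same as in $\Tree(\psi)$.

Now $G$ has bounded degrees, at most $\#E_B$ half-loops, and at most $n^{1/2}$ short
cycles. So all but $O(n^{1/2})$ edges have a tree as their radius $k$ neighbourhood.
Each edge of $B$ has at least $n/2$ lifts. We can therefore choose the $f^*$ one by
one among these edges, at distance more than $2k+1$ from $\psi$ and from each other.
This choice is $k$-faithful.

A $k$-core of $G'$ with no new edge would be a $k$-core of $G$ using no edge of $\psi$,
and there is none. A $k$-core with a new edge lies within distance $k$ of the marked
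vertices, so it embeds in $T'$. But $T'$ has no connected subgraph of positive order.
\end{proof}

\subsection{Comparing Determinants}

Fix a compact neighbourhood $\cK\subset\cU$ of $\cl$. Choose $0<\delta<\Lambda$ with
$\|(z-X_\hB)^{-1}\|\le1/\delta$ and $|z|+\sum_w\|X(w)\|\le\Lambda$ for $z\in\cK$. The
local operator
$$
Y^z=\Lambda^2-(z-X)^*(z-X)
$$
is positive semidefinite on every cover, and $\|Y^z_\hB\|\le\Lambda^2-\delta^2$. Fix a
finite $(\delta/4)$-net in $\cK$. Call a finite cover {\em good} if $Y^z$ has norm at
most $\Lambda^2-(3\delta/4)^2$ on its new functions for each $z$ in the net. By
Lemma~\ref{le_main}, for each $j$ and all sufficiently large $k$ we have, in a uniform
model,
\begin{equation}\label{eq_good}
\Prob[G\mbox{ is $k$-free and not good}]=O(n^{-j}).
\end{equation}

\begin{lemma}\label{le_compare}
For each \'etale core $\psi$ there are $k_0,n_0$ with the following property. If a
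cover $G\supset\psi$ of degree $n\ge n_0$ has a $k$-faithful choice with $k\ge k_0$,
and the resulting $G'$ is good, then \eqref{eq_match} holds.
\end{lemma}
\begin{proof}
The least singular value of $z-X_{G'}^\new$ is at least $3\delta/4$ on the net, and so
at least $\delta/2$ on $\cK$. Put $\theta=1-\delta^2/(4\Lambda^2)$. For $z\in\cK$, both
on the new functions of $G'$ and, by \eqref{eq_Tprime}, on $T'$, we have
$\|Y^z\|\le\theta\Lambda^2$ and
$$
(z-X)^{-1}=\sum_{j\ge0}\Lambda^{-2j-2}(Y^z)^j(z-X)^*.
$$
The first $J$ terms form a local operator of range $2JR$, of norm at most $J/\Lambda$
on every cover. If $k\ge(2J+1)R$, then its $F\times F$ blocks on $G'$ and on $T'$ agree.
Its old part on $G'$ has entries equal to $1/n$ times its entries on $B$. So, extending
$(z-X_{G'}^\new)^{-1}$ by zero on old functions, we have uniformly on $\cK$
\begin{equation}\label{eq_resolvents}
[(z-X_{G'}^\new)^{-1}]_F=[(z-X_{T'})^{-1}]_F+O(\theta^J+J/n).
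\end{equation}

The operator $X_G-X_{G'}$ vanishes outside $F\times F$, where it equals $\Delta_F$. It
annihilates old functions and preserves new ones. Therefore
$$
d_G(z):=\frac{\det(z-X_G^\new)}{\det(z-X_{G'}^\new)}
=\det\bigl(I-[(z-X_{G'}^\new)^{-1}]_F\,\Delta_F\bigr).
$$
The zeros of $d_G$ in $\cK$ are the eigenvalues of $X_G^\new$ there, with multiplicity.

Surround the finitely many zeros of $d_\psi$ in $\cl$ by disjoint closed discs in
$\cK$, each containing no other zero, and lying in $\Omega$ if its centre does. On the
boundaries of these discs, and on the part of $\cl$ outside them, $|d_\psi|$ is bounded
below by some $\eta>0$. By \eqref{eq_resolvents} we can choose $J$, and then $k_0$ and
$n_0$, so that $|d_G-d_\psi|<\eta$ on $\cK$. Then $d_G$ has no zeros in $\cl$ outside
the discs, and by Rouch\'e's theorem it has as many as $d_\psi$ in each disc. This
gives \eqref{eq_match}.
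\end{proof}

\subsection{Proof of Theorem~\ref{th_first}}

\begin{proof}
We define scales $L_0<L_1<\cdots<L_{r+1}$ recursively. Given $L_i$, choose $k_i$ so
large that \eqref{eq_good} holds with $k=k_i$ and
$$
j=r+1+4rL_i+\#E_B,
$$
and so that $k_i\ge k_0(\psi)$ for the finitely many \'etale cores with at most $rL_i$
edges. Set $L_{i+1}=(r+1)L_i+2k_i+2$. We discard the following events:
\begin{enumerate}
\item $\Core_{L_{r+1}}(G)$ has order more than $r$;
\item $G$ has more than $n^{1/2}$ cycles of length at most $L_{r+1}$;
\item for some $i\le r$, at most $rL_i$ switchings turn $G$ into a cover $G'$ that is
$k_i$-free and not good.
\end{enumerate}
The first two have probability $O(n^{-r-1})$ by Lemma~\ref{le_small}. In the third,
$G'$ belongs to the underlying uniform model, in which all covers are equally likely.
The cover $G$ is determined by $G'$ and the list of switched edges, which consists of at
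most $2rL_i$ directed edges of $K_n$. So each $G'$ arises from $O(n^{4rL_i})$ covers
$G$. In our model each $G$ is at most $n^{\#E_B}$ times as likely as in the uniform one.
By the choice of $j$, the third event also has probability $O(n^{-r-1})$.

Suppose that none of these events occurs. The $r+2$ cores $\Core_{L_i}(G)$ form an
increasing chain with orders in $\{0,\ldots,r\}$, and by Lemma~\ref{le_order} each
strict inclusion raises the order. So for some $i\le r$,
$$
\psi:=\Core_{L_i}(G)=\Core_{L_{i+1}}(G).
$$
This core contains $\Core_{L_0}(G)$ and has at most $rL_i\le rL_r$ edges. For large
$n$, Lemma~\ref{le_geometry} gives a $k_i$-faithful choice for which $G'$ is $k_i$-free.
As the third event does not occur, $G'$ is good. Lemma~\ref{le_compare} now gives
\eqref{eq_match}.
\end{proof}

\section{Proofs of Theorems~\ref{th_second}--\ref{th_conj}}\label{se_rest}

For large $n$, the core $\psi$ in Theorem~\ref{th_first} is feasible, since it is a
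subgraph of $G$ of bounded size.

\subsection{General Local Operators}

\begin{proof}[Proof of Theorem~\ref{th_second}]
For $1\le j\le\bar\tau$, apply Theorem~\ref{th_first} with $r=j-1$. With probability
$1-O(n^{-j})$ we have $m_G(\Omega)\le m_\psi(\cl)<m$, which is the upper bound.

Now let $\tau$ be finite, and let $\cM'\subset\cM$ be finite. By Lemma~\ref{le_order},
the union of two distinct cores of order $\tau$ has larger order. So
Lemma~\ref{le_small}(1) and the first two Bonferroni inequalities show that $G$ contains
a member of $\cM'$ with probability
\begin{equation}\label{eq_contains}
n^{-\tau}\sum_{\psi\in\cM'}\frac1{\#\Aut(\psi)}+O(n^{-\tau-1}).
\end{equation}
Apply Theorem~\ref{th_first} with $r=\tau$ and with $L_0$ at least the number of edges
of each member of $\cM'$. If its conclusion holds and $G$ contains a copy $\psi'$ of a
member of $\cM'$, then $\psi'\subset\psi$ and $\ord(\psi)\le\ord(\psi')$. Hence
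$\psi=\psi'$ and $m_G(\Omega)\ge m$. So $P_n$ is bounded below by an expression of the
form \eqref{eq_contains}, which completes~(1).

If $\bar\tau=\tau$, the two bounds show that $\sum_{\psi\in\cM}1/\#\Aut(\psi)$
converges. By the identity \eqref{eq_degrees}, a core of order $\tau$ has at most
$2\tau$ vertices that have degree at least three or a half-loop, with at least one in
each component. An automorphism of an \'etale core permutes these vertices and is
determined by this permutation. So $\#\Aut(\psi)\le(2\tau)!$, and~(2) follows.

Under the hypothesis of~(3) we have $\bar\tau=\tau$, so we may take $\cM'=\cM$. If the
conclusion of Theorem~\ref{th_first} holds and $m_G(\Omega)\ge m$, then
$m_\psi(\cl)\ge m$. By hypothesis $m_\psi(\Omega)\ge m$, so $\psi\in\cM$. Thus $P_n$ is
also bounded above by an expression of the form \eqref{eq_contains}.
\end{proof}

\begin{lemma}\label{le_expect}
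Let $\Omega$ be a window and $r\ge1$. Let $\mathcal E$ be an event on which every
feasible core $\psi\subset G$ of order less than $r$ has $m_\psi(\cl)=0$. Then
$\EE[\II_{\mathcal E}\,m_G(\Omega)]=O(n^{-r})$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{th_first}. As $m_G(\Omega)=O(n)$, the event where its conclusion
fails contributes $O(n^{-r})$. Otherwise $m_G(\Omega)\le m_\psi(\cl)$, which is bounded
because $\psi$ has bounded size. On $\mathcal E$ it vanishes unless $\ord(\psi)=r$,
which has probability $O(n^{-r})$ by Lemma~\ref{le_small}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_quant}]
Let $h$ be smooth, with compact support disjoint from $\Sigma_r$. This support lies in
a window whose closure misses $\Sigma_r$, so Lemma~\ref{le_expect} gives
$\EE\Trace h(X_G^\new)=O(n^{-r})$. Hence, in Lemma~\ref{le_smooth} with $W=1$, all the
$\cD_k(h)$ vanish, and
$$
|\EE\Trace h(X_G^\new)|\le C\|h\|_{C^{\kappa+2}}\,n^{-r}
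$$
with $C$ independent of $h$. Mollifying an indicator function gives such an $h\ge0$,
with $\|h\|_{C^{\kappa+2}}=O(\epsilon^{-\kappa-2})$, that equals $1$ at all points of
$[-\Lambda,\Lambda]$ at distance at least $\epsilon$ from $\Sigma_r$. The theorem
follows with $K=\kappa+2$.
\end{proof}

\subsection{Adjacency and Hashimoto Operators}

The next lemma is essentially known; see \cite{AFH}, \cite[Theorem~3.13]{Fr08}, and
\cite[Section~7]{FK5}. We include a short proof.

\begin{lemma}\label{le_trees}
Let $\psi$ be a finite, nonempty, \'etale $B$-graph.
\begin{enumerate}
\item Outside the disc $|z|\le\mu_1^{1/2}(B)$, the operators $H_{\Tree(\psi)}$ and
$H_\psi$ have the same spectrum. In particular $\Spec(H_\hB)$ lies in this disc.
\item If $B$ is $d$-regular, $d\ge3$, and $\nu\ge(d-1)^{1/2}$, then
$\|A_{\Tree(\psi)}\|>\lambda(\nu)$ iff $\mu_1(\psi)>\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
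Sort the directed edges of $\Tree(\psi)$ into those pointing toward $\psi$, those in
$\psi$, and those pointing away. This makes $H_{\Tree(\psi)}$ block triangular, with
middle block $H_\psi$. The $k$-th power of the last block has column sums at most $1$,
and row sums at most the largest row sum of $H_B^k$. By Schur's test that block has
spectral radius at most $\mu_1^{1/2}(B)$. Reversing edges identifies the first block
with the transpose of the last, and~(1) follows.

For~(2), any spectrum of $A_{\Tree(\psi)}$ with absolute value above
$\|A_\hB\|=2(d-1)^{1/2}$ consists of eigenvalues. Write such a value as
$\lambda(\mu)$, with $\mu$ real and $|\mu|>(d-1)^{1/2}$. Each attached branch has
adjacency norm at most $2(d-1)^{1/2}$. So, given the value at the vertex where the
branch is attached, the eigenvalue equation on the branch has exactly one square
summable solution, namely that value times $\mu^{-j}$ at depth $j$. The equation on
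$V_\psi$ becomes $A_\psi f+\mu^{-1}(dI-D_\psi)f=\lambda(\mu)f$, that is,
$(\mu^2I-\mu A_\psi+D_\psi-I)f=0$. By (F4), $\lambda(\mu)$ is an eigenvalue of
$A_{\Tree(\psi)}$ iff $\mu$ is one of $H_\psi$. The Perron-Frobenius theorem finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_AH}]
Take $\Lambda$ larger than both $\lambda$ and $\sum_w\|X(w)\|$, and let
$\Omega=\{\lambda<|z|<\Lambda\}$. This is a window, by Lemma~\ref{le_trees}(1) when
$X=H$. We have $m_\psi(\Omega)\ge1$ iff $s_X(\psi)>\lambda$, and $m_\psi(\cl)\ge1$ iff
$s_X(\psi)\ge\lambda$. Now apply Theorem~\ref{th_second} with $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_conj}]
Take $X=A$ and $\Omega=\{\lambda(\nu)+\epsilon<|z|<\Lambda\}$ with $\Lambda$ large. If
$G\in{\rm TangleFree}(\ge\nu,<r)$, then each nonempty core $\psi\subset G$ of order
less than $r$ has $\mu_1(\psi)<\nu$, and so $m_\psi(\cl)=0$ by Lemma~\ref{le_trees}(2).
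By Lemma~\ref{le_expect}, \eqref{eq_alg} is $O(n^{-r})$. Hence
$\tau_{\rm alg}(\nu,r)\ge r$.

To see that $\tau_{\rm tang}$ is finite, take any cover of large degree $n$ from the
model; in a cyclic model delete one edge over each whole-loop of $B$. The result is
feasible and has average degree $d-O(1/n)>2(d-1)^{1/2}$. By Lemma~\ref{le_trees}(2) it
has a component with $\mu_1>(d-1)^{1/2}$.

A connected graph with $\mu_1>1$ has positive order, and pruning its leaves changes
neither $\mu_1$ nor the order. So Lemma~\ref{le_trees}(2) gives
$\tau_{\rm tang}=\tau_A(\rho_A)$. Fix a feasible core $\psi$ of this order with
$s_A(\psi)>\rho_A$. For $\rho_A<\lambda<s_A(\psi)$ we have
$\tau_A(\lambda)=\tau_{\rm tang}$, and each feasible core of smaller order has
$s_A\le\rho_A<\lambda$. Theorem~\ref{th_AH} completes the proof.
\end{proof}

\section{An Example, and the Remaining Thresholds}\label{se_example}

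Let $B$ be a bouquet of $k\ge2$ whole-loops, with the permutation model, so that $G$ is
a random $d$-regular graph with $d=2k$. Let $1\le j<k$ satisfy $2j+1>(d-1)^{1/2}$. We
claim that for all $\lambda<\lambda(2j+1)$ sufficiently close to $\lambda(2j+1)$,
$$
\Prob[\rho^\new(A_G)>\lambda]=\binom k{j+1}n^{-j}+O(n^{-j-1}).
$$
The order of magnitude here is that found in \cite{CGTV}. By \eqref{eq_degrees}, a
connected core of order $i$ has degrees at most $2i+2$, so $\mu_1\le2i+1$. Its Hashimoto
matrix is irreducible, so equality forces it to be regular, and hence a bouquet of
$i+1$ whole-loops. Thus $\tau=\bar\tau=j$ for $\lambda$ just below $\lambda(2j+1)$, and
$\cM$ is finite by Theorem~\ref{th_second}(2). Increasing $\lambda$ further leaves only
the $\binom k{j+1}$ bouquets in $\cM$, and they have no nontrivial automorphisms.

Our formulas do not cover a threshold that equals $s_X(\psi)$ for a feasible core of
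order at most $\tau_X(\lambda)$. There Theorem~\ref{th_second} still bounds the
probability between constant multiples of $n^{-\tau}$ and $n^{-\bar\tau}$, and these
exponents agree except at the jumps of the step function $\tau_X$. To say more one must
know on which side of its limiting position an outlier falls, and we leave this
question open.

\end{document}
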